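# Global weak solutions of the Navier–Stokes–Fourier system for an ideal gas with degenerate viscosity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global weak solutions of the heat-conducting compressible Navier–Stokes equations for an ideal polytropic gas in $\mathbb R^2$ and $\mathbb R^3$. The data may be large and contain vacuum, and the viscosities satisfy the Bresch–Desjardins relation. No cold pressure, radiation, drag or capillarity is added. Mass, momentum and total energy are conserved locally, and the local entropy inequality holds.

## 1. Introduction

For $d\in\{2,3\}$, consider on $(0,\infty)\times\mathbb R^d$ the system
$$
\begin{aligned}
&\partial_t\rho+\operatorname{div}(\rho u)=0,\\
&\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla p=\operatorname{div}\mathbb S,\\
&\partial_t(\rho E)+\operatorname{div}(\rho Eu+pu-\mathbb Su-\kappa\nabla\theta)=0,
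\end{aligned}\tag{1.1}
$$
with far field $(\rho,u,\theta)=(1,0,1)$ and
$$p=\rho\theta,\qquad E=\tfrac12|u|^2+c_v\theta,\qquad \mathbb S=\mathbb S[u]=2\mu(\rho)\mathbb Du+\lambda(\rho)\operatorname{div}u\,I .$$
The constant $c_v>0$ is arbitrary. We write $\mathbb Du$ and $\mathbb Au$ for the symmetric and antisymmetric parts of $\nabla u=(\partial_ju_i)$, and $Q=Q[u]=\mathbb S[u]:\nabla u$.

### Previous results

For barotropic flow with degenerate viscosity, global weak solutions are due to Vasseur–Yu [20], Li–Xin [15] and Bresch–Vasseur–Yu [4]. For the full system, the main results are the following.

* Feireisl [6] and Feireisl–Novotný [7] construct large-data solutions in which a thermal or entropy inequality replaces the local energy equation. Their pressure laws exclude the ideal gas.
* Bresch–Desjardins [2] prove stability of weak solutions that satisfy the local energy equation. They use density-dependent viscosities and $\kappa\simeq(1+\rho)(1+\theta^a)$, and need an additional *cold pressure* that is singular at vacuum. Mucha–Pokorný–Zatorska [18] give a construction for mixtures, also with cold pressure.
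* The preprint of Guo–Xie [9] addresses the removal of the cold pressure. To my knowledge it concerns periodic solutions of variational type, without the local energy equation.
* For the ideal gas in $\mathbb R^3$, Huang–Li [10] allow vacuum but require small energy.
* Lei–Song [14] recently obtained large strong solutions for the ideal gas in two dimensions, with constant shear viscosity and density-dependent bulk viscosity.

### The result

Assume the following.

**(H1)** $\mu\in C^\infty(0,\infty)$, $\lambda=2(\rho\mu'-\mu)$ and $\mu\ge c\rho$. Moreover $\alpha_1\mu\le\rho\mu'\le\alpha_2\mu$, where $\frac23<\alpha_1\le1\le\alpha_2<\infty$.

**(H2)** $\kappa$ is smooth on $[0,\infty)\times(0,\infty)$. For some $a\ge2$, with $\kappa_0(\theta)=\kappa(0,\theta)$ and $\kappa_1=\kappa-\kappa_0$,
$$c(1+\rho)(1+\theta^a)\le\kappa\le C(1+\rho)(1+\theta^a),\qquad|\kappa_1|\le C\rho(1+\theta^a).$$

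Examples are $\mu=\rho$, or $\mu=\rho^\alpha+\rho^\beta$ with $\frac23<\alpha\le1\le\beta$, together with $\kappa=(1+\rho)(1+\theta^a)$. Put
$$Z(\rho)=\int_1^\rho\frac{\mu'(r)}{\sqrt r}dr,\qquad K(\theta)=\int_0^\theta\kappa_0,\qquad s=c_v\log\theta-\log\rho,$$
$$\eta=\tfrac12\rho|u|^2+c_v\rho(\theta-1-\log\theta)+\rho\log\rho-\rho+1,\qquad\langle x\rangle=\sqrt{1+|x|^2}.$$

**Theorem.** *Assume (H1) and (H2). Let $\rho_0\ge0$ and $\theta_0\ge\theta_*>0$, with*
$$Z(\rho_0)\in H^1(\mathbb R^d),\qquad\sqrt{\rho_0}\,u_0\in L^2,\qquad\sqrt{\rho_0}\,(\sqrt{\theta_0}-1)\in L^2 .$$
*Then there is a triple $(\rho,u,\theta)$ on $[0,\infty)\times\mathbb R^d$ with the following properties on every interval $[0,T]$.*

1. *We have $\rho\in C_tL^2_{loc}$, $Z(\rho)\in L^\infty_tH^1$, $\eta\in L^\infty_tL^1$, $\theta\ge c_T>0$, $\theta-1\in L^2_tH^1$ and $\sqrt\kappa\,\nabla\theta/\theta\in L^2_{t,x}$.*

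2. *There is $\mathbb T\in L^2_{t,x}$ with*
$$\nabla(\mu u)=\sqrt\mu\,\mathbb T+\sqrt\rho\,u\otimes\nabla Z(\rho).\tag{1.2}$$
*As in [4], this defines the velocity gradient: $\nabla u=\mathbb T/\sqrt\mu$ on $\{\rho>0\}$. On the vacuum, $u$, $\mathbb S$ and $Q$ are set to zero.*

3. *We have $\langle x\rangle^{-3}\rho|u|^3\in L^1_{t,x}$. The functions $\mathbb Su$, $pu$, $K(\theta)$ and $\kappa_1\nabla\theta$ are locally integrable.*

4. *All three equations (1.1) hold in distributions, with the given initial data. The heat flux is written in Kirchhoff form, $\kappa\nabla\theta=\nabla K(\theta)+\kappa_1\nabla\theta$.*

5. *In distributions, with the given initial data,*
$$\partial_t(\rho s)+\operatorname{div}\Big(\rho su-\frac{\kappa\nabla\theta}\theta\Big)\ge\frac Q\theta+\frac{\kappa|\nabla\theta|^2}{\theta^2}.$$

To my knowledge, this is the first existence theorem for the three-dimensional ideal gas with large non-symmetric data in which the local energy equation holds. It does not cover constant viscosities.

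### Method

The key idea is *renormalization in the velocity*, introduced by Lacroix-Violet–Vasseur [11] and developed by Bresch–Vasseur–Yu [4]: the equation for $\rho\varphi(u)$ has a remainder controlled by $\|\nabla^2\varphi\|_\infty$. We use it in three ways.

* It gives a tail estimate of Mellet–Vasseur type [17], which closes a one-step smooth approximation (§§2–3).
* The function $\varphi(u)=|u|u$ has bounded Hessian, so the kinetic moment lemma of Lions–Perthame [16] can be adapted to the fluid. This bounds $\rho|u|^3$ without cold pressure (§5). This step uses the whole space.
* It shows that the limiting viscous dissipation does not charge the vacuum (§6). From this we obtain strong convergence of the temperature, even inside the vacuum (§7).

## 2. Smooth approximate solutions

### 2.1. Preliminaries

The symbol $\iint$ denotes integration over $(0,T)\times\mathbb R^d$, and "loc" refers to sets $[0,T]\times B$ with $B$ bounded. We may assume $\theta_*\le1$.

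Hypothesis (H1) gives
$$
\begin{gathered}
Q[u]\ge c\mu|\mathbb Du|^2,\qquad|\mathbb S[u]|\le C\mu|\mathbb Du|,\qquad\mu'\ge c,\\
\mu/\sqrt\rho\le C(1+|Z|),\qquad\mu^3/\rho^2\le C(1+|Z|^3).
\end{gathered}\tag{2.1}
$$
For the second line, use $\mu\le\mu(1)\rho^{\alpha_1}$ when $\rho\le1$ and $(\mu/\sqrt\rho)'\le Z'$ when $\rho\ge1$. Also, $\sqrt\rho$ is a Lipschitz function of $Z$.

If $|V|\le C_0$, Poincaré's inequality on cubes of volume $2C_0$ gives
$$\|F\|_{H^1}^2\le C(C_0)\Big(\|\nabla F\|_2^2+\int_{\mathbb R^d\setminus V}F^2\Big).\tag{2.2}$$
We always use $V=V(t)=\{\rho\notin[\frac12,2]\}\cup\{\theta>2\}$, which satisfies $|V|\le C\int\eta$.

Fix a smooth nonincreasing $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $M\ge3$ let $g_M(r)=\chi(\log r/\log M)$. Then $g_M=1$ on $[0,M]$, $g_M=0$ on $[M^2,\infty)$, and
$$r|g_M'|+r^2|g_M''|\le C/\log M.$$
For $\xi\in\mathbb R^d$ set
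$$G_M(\xi)=\int_0^{|\xi|}g_M(r)r\,dr,\qquad\Pi_M(\xi)=\nabla G_M(\xi)=g_M(|\xi|)\xi.$$

### 2.2. Data and viscosities

Choose smooth data, equal to $(1,0,1)$ outside compact sets, with $\rho_{0n}>0$ and $\theta_{0n}\ge\theta_*$, such that $Z(\rho_{0n})\to Z(\rho_0)$ in $H^1$ and
$$\sqrt{\rho_{0n}}\,u_{0n}\to\sqrt{\rho_0}\,u_0,\qquad\sqrt{\rho_{0n}}(\sqrt{\theta_{0n}}-1)\to\sqrt{\rho_0}(\sqrt{\theta_0}-1)\qquad\text{in }L^2.$$
To do so, first mollify and cut off $(1-\frac1n)Z(\rho_0)$. Then mollify and cut off $\sqrt{\rho_0/\rho_{0n}}\,u_0$ and $\max\{\sqrt{\rho_0/\rho_{0n}}(\sqrt{\theta_0}-1),\sqrt{\theta_*}-1\}$. We may assume that these convergences also hold a.e. Then $\int\eta_{0n}\le C$, and by Vitali's theorem
$$\omega_0(M):=\sup_n\int_{|u_{0n}|>M}\rho_{0n}|u_{0n}|^2\to0\qquad(M\to\infty).$$

Take $R_n\ge n$ with $R_n^{-1}\le\rho_{0n}\le R_n$. Let $\mu_n=\mu$ on $[R_n^{-1},R_n]$. Extend it by interpolating $\rho\mu_n'/\rho^0\mu_n$ smoothly, within $[\alpha_1,\alpha_2]$, to the value $1$ outside $[(2R_n)^{-1},2R_n]$. Then (H1) holds uniformly in $n$, and $\mu_n'$ is bounded for each $n$. The associated functions $Z_n$ converge to $Z$ locally uniformly on $[0,\infty)$. We omit the index $n$ until §4.

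### 2.3. The approximate system

Let $\varepsilon=1/n$ and $\Lambda\ge9$. Choose a smooth nondecreasing $\nu:[0,\infty)\to[0,1]$, zero on $[0,\Lambda]$ and equal to $1$ near infinity, such that
$$f(r)=\exp\Big(-\int_0^r\nu(r')\frac{dr'}{r'}\Big)\quad\text{satisfies}\quad\nu\sqrt f\le\Lambda^{-1}.$$
It suffices to keep $\nu$ at the level $\Lambda^{-1}$ until $f\le\Lambda^{-2}$. The function $rf(r)$ is bounded. Writing $f=f(|u|)$, set
$$\tilde u=fu,\qquad u^\sharp=u-\tilde u,\qquad v=\frac{2\nabla\mu(\rho)}\rho,\qquad U=\tilde u-\varepsilon v,\qquad D_t=\partial_t+U\cdot\nabla.$$
Note that $v$ is a gradient and $\sqrt\rho\,v=2\nabla Z(\rho)$. We solve
$$
\begin{aligned}
&\partial_t\rho+\operatorname{div}(\rho U)=0,\\
&\rho D_tu+\nabla p=\operatorname{div}\mathbb S,\\
&c_v\rho D_t\theta-\operatorname{div}(\kappa\nabla\theta)=Q-p\operatorname{div}u.
\end{aligned}\tag{2.3}
$$
This is a two-velocity system of Brenner type (compare [3, 8]) with a truncated transport velocity.

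With $\hat u=u/|u|$ we have $\nabla\tilde u=f(I-\nu\hat u\otimes\hat u)\nabla u$. An antisymmetric matrix satisfies $|\mathbb A\hat u|^2\le\frac12|\mathbb A|^2$. Hence
$$
\begin{gathered}
|\nabla\tilde u|\le f|\nabla u|,\qquad\mathbb A\tilde u:\mathbb Au\ge\tfrac14f|\mathbb Au|^2-|\mathbb Du|^2,\\
|\mathbb Du^\sharp|\le\mathbf 1_{|u|>\Lambda}|\mathbb Du|+\Lambda^{-1}\sqrt f\,|\nabla u|.
\end{gathered}\tag{2.4}
$$

Smooth solutions satisfy the renormalized equation
$$\partial_t(\rho\varphi(u))+\operatorname{div}\big(\rho\varphi(u)U-(\mathbb S-pI)\nabla\varphi(u)\big)=-(\mathbb S-pI):\big(\nabla^2\varphi(u)\nabla u\big).\tag{2.5}$$
Testing (2.3) with $\log\rho$, $u$ and $1-1/\theta$ gives
$$\frac d{dt}\int\eta+\int\Big(\frac Q\theta+\frac{\kappa|\nabla\theta|^2}{\theta^2}+\varepsilon\nabla\rho\cdot v\Big)=\int\rho\operatorname{div}u^\sharp.\tag{2.6}$$
Since $\mu\ge c\rho$, we have $Q-p\operatorname{div}u\ge-C\rho\theta^2$. The minimum principle then gives, uniformly in $n$ and $\Lambda$,
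$$\theta\ge(\theta_*^{-1}+Ct)^{-1}.\tag{2.7}$$

**Proposition 1.** *System (2.3) has a global smooth solution with $\rho,\theta>0$ and $(\rho-1,u,\theta-1)\in C^1([0,\infty);H^l)$ for every $l$.*

*Proof.* The principal part is block diagonal and strongly parabolic, with coefficients depending only on $(\rho,\theta)$. By the standard energy method [19, Ch. 15] there is a local solution. It continues as long as $\rho$ and $\theta$ stay bounded below and some $C^{2+\delta}$ norm stays bounded.

Besides the De Giorgi–Nash and Schauder estimates [12], we use two linear results on bounded time intervals.

* If $A$ is bounded and uniformly elliptic and $B$ is bounded, the fundamental solution of $\partial_tr=\operatorname{div}(A\nabla r-Br)$ has two-sided Gaussian bounds [1].
* Suppose $\partial_tm-\operatorname{div}(A\nabla m)=\operatorname{div}F$ with $C_c^\infty$ data, where $A$ is bounded, uniformly continuous and satisfies the Legendre–Hadamard condition. Then for $1<q<\infty$ [5],
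$$\mathcal N_q(m):=\|m\|_{L^qW^{1,q}}+\|\partial_tm\|_{L^qW^{-1,q}}\le C(1+\|F\|_{L^q}).$$

Suppose the existence time is finite. In this proof, constants may depend on that time, on $n$ and on $\Lambda$, and norms are taken in space-time.

*Density.* We have $\partial_t\rho=\operatorname{div}(2\varepsilon\mu'\nabla\rho-\tilde u\rho)$ with $\tilde u$ bounded. So $\rho$ is bounded above and below, and it is uniformly Hölder continuous. The right side of (2.6) equals
$$-\int\nabla\rho\cdot u^\sharp\le\frac\varepsilon2\int\nabla\rho\cdot v+C\int\eta.$$
Thus $\int\eta\le C$. Consequently $u,\rho-1\in L^\infty L^2$, $|V(t)|\le C$ and $\theta-1\in L^2H^1$. Then $\tilde u\in L^q$, and hence $\nabla\rho\in L^q$, for all $2\le q<\infty$.

*Velocity.* The momentum $m=\rho u$ solves $\partial_tm-\operatorname{div}(\mathbb S[m]/\rho)=\operatorname{div}F$, where
$$|F|\le C\big(|\rho-1|+|\theta-1|+(|\tilde u|+|\nabla\rho|)|m|\big).$$
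Therefore $\mathcal N_q(m)\le C(1+\|\theta-1\|_q+\|m\|_\infty)$. For $q>d+2$, $\mathcal N_q$ controls a Hölder norm. Interpolating with $L^\infty L^2$ absorbs $\|m\|_\infty$, so
$$\|u\|_{C^\delta}+\|\nabla u\|_q\le C(1+\|\theta-1\|_q).$$

*Temperature.* Let $\Theta=(\theta-2)_+$ and test the temperature equation with $\Theta^{q-2}$. Using $\kappa\ge c\Theta^2$ and (2.2),
$$\iint\Theta^{q+1}\le C\iint|\nabla\Theta^{(q+1)/2}|^2\le C+C\iint(|\nabla u|^2+\theta^2)\Theta^{q-2}\le C+C\iint\Theta^q.$$
The support of $\Theta$ has bounded measure. Hence $\theta-1$, $\nabla u$ and $Q-p\operatorname{div}u$ are bounded in $L^q$ for all large $q$.

De Giorgi's iteration with the test functions $(\theta-k)_+$ now bounds $\theta$. It uses only the lower bound on $\kappa$, and the drift cancels by the mass equation. The temperature equation is then uniformly parabolic, with drift and source in $L^q$, so $\theta$ is uniformly Hölder continuous.

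Divergence-form Schauder estimates give Hölder bounds for $\nabla\rho$, $\nabla m$ and $\nabla\theta$, in that order. The non-divergence estimates then give $C^{2+\delta}$ bounds, so the solution continues. ∎

## 3. Uniform estimates

From now on, constants may depend on $T$, the data and (H1)–(H2), but not on $n$ or $\Lambda$. Put
$$r_M=(\mathbb S-pI):\nabla\big(u-\Pi_M(u)\big).$$

**Proposition 2.** *Suppose that, for some $t_1\le T$,*
$$\int_0^{t_1}\!\!\int\mu|\mathbb Du^\sharp|^2\le\varepsilon.\tag{3.1}$$
*Then, on $[0,t_1]$,*
$$\sup_t\Big(\int\eta+\|Z(\rho)\|_{H^1}+\|\sqrt\rho-1\|_{H^1}\Big)+\|\theta-1\|_{L^2H^1}\le C,\tag{3.2}$$
$$\iint\big(Q+\mu f|\nabla u|^2+\varepsilon\mu|\nabla v|^2+\rho(\theta-1)^2\big)\le C,\tag{3.3}$$
$$\iint\kappa\theta^{-9/8}|\nabla\theta|^2+\iint_{\theta>2}\rho\theta^{a+11/8}\le C.\tag{3.4}$$
*Moreover, there is a function $\omega(M)\to0$, independent of $n$, $\Lambda$ and $t_1$, such that for $3\le M\le\sqrt\Lambda$,*
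$$\sup_t\int_{|u|>2M^2}\rho|u|^2+\iint_{|u|>M^2}Q+\iint|r_M|\le\omega(M).\tag{3.5}$$

*Proof.* **Entropy.** Since $u^\sharp=0$ for $|u|\le\Lambda$, the right side of (2.6) is at most $C\int\mu|\mathbb Du^\sharp|^2+C\int\eta$. Gronwall's lemma, $a\ge2$ and (2.2) give
$$\sup_t\int\eta+\iint(1+\rho)|\nabla\theta|^2+\|\theta-1\|_{L^2H^1}^2\le C.$$
Using $\rho\le2+2(\sqrt\rho-1)^2$ and $H^1\subset L^4$, we also get
$$\int\rho(\theta-1)^2\le C\|\theta-1\|_{H^1}^2\Big(1+\int\rho|v|^2\Big).\tag{3.6}$$

**Kinetic energy and BD entropy.** We have $|\nabla\rho|\le C\rho|v|$ and
$$-\int\nabla p\cdot u=\int\rho(\theta-1)\operatorname{div}u-\int\nabla\rho\cdot u.$$
Hence
$$\frac d{dt}\int\rho|u|^2+\int Q\le C\int\rho\big((\theta-1)^2+|u|^2+|v|^2\big).\tag{3.7}$$

Taking the gradient of $\partial_t\mu+\operatorname{div}(\mu U)+\frac\lambda2\operatorname{div}U=0$ gives $\rho D_tv=-\operatorname{div}(\mathbb S[U]-2\mu\mathbb AU)$. Therefore
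$$\rho D_t(u+v)+\nabla p=\operatorname{div}\big(2\mu\mathbb A\tilde u+\mathbb S[u^\sharp]+\varepsilon\mathbb S[v]\big).$$
Test this with $u+v$. Use (2.4), the symmetry of $\nabla v$, and $\nabla p\cdot v\ge\rho\nabla\theta\cdot v$. Young's inequality gives
$$
\begin{aligned}
&\frac d{dt}\int\rho|u+v|^2+c\int\mu\big(f|\mathbb Au|^2+\varepsilon|\nabla v|^2\big)\\
&\qquad\le C\int\Big(Q+\frac\mu\varepsilon|\mathbb Du^\sharp|^2+\rho\big(|\nabla\theta|^2+(\theta-1)^2+|u|^2+|v|^2\big)\Big).
\end{aligned}
$$
Add a large multiple of (3.7). Then (3.1), (3.6) and Gronwall's lemma bound $\int\rho|v|^2$ and give (3.3). With (2.2) this also gives (3.2).

**Temperature.** Test the temperature equation with $1-\theta^{-1/8}$. The primitive of this function that vanishes at $1$ lies between $0$ and $\theta-1-\log\theta$. So
$$\tfrac18\iint\kappa\theta^{-9/8}|\nabla\theta|^2\le C+\iint\big(Q+\rho|\theta-1||\operatorname{div}u|\big)\le C.$$
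By (2.2) and $H^1\subset L^6$, the function $\theta^{a+7/8}\mathbf 1_{\theta>2}$ is bounded in $L^1L^3$. With all norms taken over $\{\theta>2\}$,
$$\int_{\theta>2}\rho\theta^{a+11/8}\le\|\rho\theta\|_1^{1/2}\|\rho\|_3^{1/2}\|\theta^{a+7/8}\|_3.$$
This proves (3.4). Since $a+\frac{11}8>3$ and $\int_{|u|>M}\rho\le CM^{-2}$, Hölder's inequality yields
$$\iint_{|u|>M}\rho\theta^2\le CM^{-2/3}\qquad(M\ge1).\tag{3.8}$$

**Tails.** Write $r_M=(1-g_M(|u|))Q+r_M'$, where
$$|r_M'|\le Cp|\mathbb Du|\mathbf 1_{|u|>M}+\frac C{\log M}(|\mathbb S|+p)|\nabla u|\mathbf 1_{M<|u|<M^2}.$$
Because $M^2\le\Lambda$, we have $f=1$ on the last set. So (3.3) and (3.8) give $\iint|r_M'|\le C/\log M$.

Apply (2.5) to $\varphi=\frac12|\xi|^2-G_M$; its right side is then $-r_M$. This $\varphi$ is nonnegative, vanishes for $|\xi|\le M$, and is at least $|\xi|^2/4$ for $|\xi|\ge2M^2$. Integration gives (3.5) with $\omega(M)=C\omega_0(M)+C/\log M$. ∎

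**Choice of $\Lambda$.** Take $T=n$. As long as (3.1) holds, (2.4), (3.3) and (3.5) give
$$\int_0^{t_1}\!\!\int\mu|\mathbb Du^\sharp|^2\le C\omega(\sqrt\Lambda)+C\Lambda^{-2}.$$
Choose $\Lambda=\Lambda_n\ge n$ so that the right side is at most $\varepsilon/2$. By continuity, (3.1) holds with $t_1=n$.

Thus, for each fixed $T$, estimates (3.1)–(3.5) hold on $[0,T]$ uniformly in $n\ge T$. In particular, $\sqrt\rho\,U$ is bounded in $L^\infty L^2$ and $\sqrt\mu\operatorname{div}U$ is bounded in $L^2L^2$.

## 4. First passage to the limit

We pass to subsequences without comment, diagonally in $T$. From now on $\mu_n$ stands for $\mu_n(\rho_n)$, and similarly for the other coefficients.

**Density.** The sequence $\rho_n$ is bounded in $L^\infty W^{1,3/2}_{loc}$, and $\partial_t\rho_n$ is bounded in $L^\infty W^{-1,3/2}_{loc}$. Hence $\rho_n\to\rho$ in $C_tL^2_{loc}$ and a.e.

By (2.1) and (3.2), the functions $\sqrt{\mu_n}$, $\lambda_n/\sqrt{\mu_n}$ and $\mu_n/\sqrt{\rho_n}$ converge in $L^2_{loc}$ to the corresponding functions of $\rho$, which vanish on the vacuum. Also $\nabla Z_n(\rho_n)\rightharpoonup\nabla Z(\rho)$.

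**Convergence off the vacuum.** The sequences $\rho_n\Pi_M(u_n)$ and $\rho_ne^{-\theta_n}$ are bounded in $L^2W^{1,1}_{loc}$. By (2.5) and the temperature equation, their time derivatives have the form $F_n+\operatorname{div}H_n$ with $F_n,H_n$ bounded in $L^1_{loc}$. The Aubin–Lions–Simon lemma makes both sequences precompact in $L^1_{loc}$.

Since $\rho_n|u_n-\Pi_M(u_n)|\le\rho_n|u_n|^2/M$, the sequence $\rho_nu_n$ is precompact too. Thus
$$u_n\to u,\qquad\theta_n\to\theta\qquad\text{a.e. on }\{\rho>0\}.$$
Here $\theta$ is defined everywhere by $\theta_n-1\rightharpoonup\theta-1$ in $L^2H^1$, and we set $u=0$ on the vacuum. The bounds (2.7), (3.2) and (3.8), and the second bound in (3.4), pass to the limit. Moreover $\sqrt\rho\,\nabla\theta\in L^2$.

Hölder's inequality and Vitali's theorem give the following principle.

> **(C)** Suppose $F_n\to F$ a.e. on $\{\rho>0\}$, and $\rho_n|F_n|^{r'}$ is bounded in $L^1_{loc}$ for some $r'>r\ge1$. Then $\rho_n^{1/r}F_n\to\rho^{1/r}F$ in $L^r_{loc}$.

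Combining (C) with (3.4) and (3.5), we obtain, in $L^2_{loc}$,
$$\sqrt{\rho_n}u_n,\ \sqrt{\rho_n}\tilde u_n,\ \sqrt{\rho_n}U_n\to\sqrt\rho\,u,\qquad\sqrt{\rho_n}\,\theta_n^{r/2}\to\sqrt\rho\,\theta^{r/2}\quad(0\le r<a+\tfrac{11}8).\tag{4.1}$$

**Stress.** By (2.4) and (3.3), $\sqrt{\mu_n}\nabla\tilde u_n\rightharpoonup\mathbb T$ in $L^2$. Passing to the limit in the product rule for $\nabla(\mu_n\tilde u_n)$ gives (1.2). By (3.1), $\sqrt{\mu_n}\mathbb Du_n$ converges weakly to the symmetric part of $\mathbb T$. Hence $\mathbb S_n\rightharpoonup\mathbb S$ in $L^1_{loc}$. The mass and momentum equations follow, with their initial data.

**Renormalization.** Let $\varphi\in C_c^\infty(\mathbb R^d)$ be supported in $\{|\xi|\ge1\}$. For large $n$, (3.3) and (3.8) bound the right side of (2.5) in $L^1$ by $C\|\nabla^2\varphi\|_\infty$. The products of $\nabla\varphi(u_n)$ with $\sqrt{\mu_n}$ and with $\lambda_n/\sqrt{\mu_n}$ converge in $L^2_{loc}$. So for $\zeta\in C_c^\infty([0,T)\times\mathbb R^d)$,
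$$
\begin{aligned}
\Big|\int\rho_0\varphi(u_0)\zeta(0)+\iint\Big(\rho\varphi(u)(\partial_t\zeta+u\cdot\nabla\zeta)-(\mathbb S-pI)\nabla\varphi(u)\cdot\nabla\zeta\Big)\Big|&\\
\le C\|\nabla^2\varphi\|_\infty\|\zeta\|_\infty.&
\end{aligned}\tag{4.2}
$$

## 5. The third moment of the velocity

**Proposition 3.** *For every $T$, $\iint\langle x\rangle^{-3}\rho|u|^3<\infty$. Moreover $\mathbb Su\in L^1_{loc}$.*

*Proof.* For a.e. $t$, the set $\{|u|>1\}$ has measure at most $|V(t)|+2\int\rho|u|^2\le C$. By (2.1), (3.2) and (3.8),
$$\iint_{|u|>1}\frac{\mu^3}{\rho^2}\le C,\qquad F:=\frac{|\mathbb S|+p}{\sqrt\mu}\mathbf 1_{|u|>1}\in L^2.\tag{5.1}$$
Since $\mu\le\rho+\mu^3/\rho^2$, it also follows that $(|\mathbb S|+p)\mathbf 1_{|u|>1}\in L^1$.

Let $\vartheta(t)=\chi(3t/T)$. In (4.2) take
$$\varphi_i(\xi)=(1-\chi(|\xi|))\,g_M(|\xi|)^2|\xi|\xi_i,\qquad\zeta_i=\vartheta(t)\,\chi(|x|/R)\frac{x_i}{\langle x\rangle},$$
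and sum over $i$. Uniformly in $M$,
$$|\varphi_i|\le|\xi|^2,\qquad|\nabla\varphi_i|\le Cg_M|\xi|\mathbf 1_{|\xi|>1},\qquad|\nabla^2\varphi_i|\le C.$$
For fixed $M$ all the fluxes are globally integrable, so we may let $R\to\infty$.

The matrix $\nabla(x/\langle x\rangle)$ is bounded below by $\langle x\rangle^{-3}I$ and has norm at most $C\langle x\rangle^{-1}$. The region $|u|\le2$ is controlled by the kinetic energy. Hence the finite quantity
$$X_M=\iint\vartheta\,\rho\,g_M(|u|)^2|u|^3\langle x\rangle^{-3}$$
satisfies
$$X_M\le C+C\iint\vartheta F\sqrt\mu\,\frac{g_M|u|}{\langle x\rangle}\le C+C\|F\|_2\,X_M^{1/3}\Big(\iint_{|u|>1}\frac{\mu^3}{\rho^2}\Big)^{1/6}.$$
So $X_M\le C$. Let $M\to\infty$ and recall that $T$ is arbitrary.

Finally, $\sqrt\mu\,|u|=(\rho|u|^3)^{1/3}(\mu^3/\rho^2)^{1/6}\in L^2_{loc}$, which gives $\mathbb Su\in L^1_{loc}$. ∎

## 6. The dissipation does not charge the vacuum

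Let $\overline Q$ be the weak-$*$ limit of $Q_n$ as finite measures on $[0,T]\times\mathbb R^d$. Let $\mathcal V$ be the Borel set of points $(t,x)$ such that $\{\rho(t,\cdot)=0\}$ has Lebesgue density $1$ at $x$. This makes sense for every $t$, since $\rho\in C_tL^2_{loc}$.

**Proposition 4.** $\overline Q(\mathcal V)=0$.

*Proof.* For $R\ge3$ put
$$\gamma(r)=g_R(r)g_R(1/r),\qquad\beta(r)=g_{R^2}(1/r).$$
Then $|r\gamma'|\le C/\log R$, $\beta=0$ near $0$, and $\beta=1$ on $\operatorname{supp}\gamma\subset[R^{-2},R^2]$.

The gradient $\nabla\beta(\rho_n)$ is bounded in $L^\infty L^2$. By (4.1),
$$\partial_t\beta(\rho_n)=-U_n\cdot\nabla\beta(\rho_n)-\rho_n\beta'(\rho_n)\operatorname{div}U_n$$
is locally equi-integrable. Thus $\nabla\beta(\rho)\in L^2$ and $\partial_t\beta(\rho)\in L^1_{loc}$. Both derivatives vanish a.e. on $\{\beta(\rho)=1\}$, and hence a.e. where $\gamma(\rho)\ne0$.

Let $\beta_\ell(t,x)$ be the average of $\beta(\rho(t,\cdot))$ over $B(x,\ell)$. This function is continuous, and it tends to $0$ on $\mathcal V$ as $\ell\to0$.

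Fix $\phi\in C_c^\infty(\mathbb R^d)$ with $0\le\phi\le1$, and set
$$\zeta=\phi\,(1-\gamma(\rho_n)\beta_\ell)\ge\phi\,(1-\beta_\ell).$$
For $\varphi=G_M$, the right side of (2.5) is $-Q_n+p_n\operatorname{div}u_n+r_M$. Test with $\zeta$ and drop the term at time $T$, which has the favorable sign:
$$
\begin{aligned}
\iint Q_n\zeta\le{}&\omega(M)+\iint p_n|\operatorname{div}u_n|\zeta\\
&+C_M\Big(\int\rho_{0n}\zeta(0)+\iint\big(\rho_n|D_t\zeta|+(|\mathbb S_n|+p_n)|\nabla\zeta|\big)\Big).
\end{aligned}
$$
We let $n\to\infty$, then $\ell\to0$, then $R\to\infty$. There are three kinds of terms.

*A derivative falls on $\gamma(\rho_n)$.* We have
$$|D_t\gamma(\rho_n)|\le\frac{C|\operatorname{div}U_n|}{\log R},\qquad\sqrt{\mu_n}\,|\nabla\gamma(\rho_n)|\le\frac{C\sqrt{\rho_n}\,|v_n|}{\log R}.$$
Since $(|\mathbb S_n|+p_n)/\sqrt{\mu_n}$ is bounded in $L^2_{loc}$, these terms are at most $C_M/\log R$.

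*A derivative falls on $\beta_\ell$.* Here $\rho_n\le R^2$, so these terms are at most
$$C_{M,R}\big(\|\phi\gamma(\rho_n)\partial_t\beta_\ell\|_1+\|\phi\gamma(\rho_n)\nabla\beta_\ell\|_2\big).$$
This tends to $0$ as $n\to\infty$ and then $\ell\to0$, because $\gamma(\rho)\nabla_{t,x}\beta(\rho)=0$.

*The remaining terms.* Let $F_n=\sqrt{\mu_n}+\sqrt{\rho_n}\theta_n$. It converges in $L^2_{loc}$ to a function that vanishes on the vacuum. These terms are at most
$$C_M\|F_n(1-\gamma(\rho_n)\beta_\ell)\|_{L^2((0,T)\times\operatorname{supp}\phi)}+C_M\int\rho_{0n}\zeta(0).$$
After the first two limits, $1-\gamma(\rho_n)\beta_\ell$ becomes $1-\gamma(\rho)$. Both expressions then tend to $0$ as $R\to\infty$, by dominated convergence.

Fatou's lemma now gives $\int_{\mathcal V}\phi\,d\overline Q\le\omega(M)$. Let $M\to\infty$. ∎

## 7. Strong convergence of the temperature

The equation gives no control of $\partial_t\theta_n$ in the vacuum. We must exclude both oscillation and concentration there.

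**Proposition 5.** *$K(\theta_n)\to K(\theta)$ in $L^1_{loc}$.*

Write $z_n=K(\theta_n)$ and $z=K(\theta)$, and fix $0\le\phi\in C_c^\infty(\mathbb R^d)$. We will compare $z_n$ with a harmonic extension of $\min(z,k)$ into the vacuum.

All local bounds from §3 are uniform under translations in $x$. Hence the local convergences of §4 also hold globally against exponentially decaying weights.

### Step 1. A test function adapted to the vacuum

Let $b(r)=r/(1+r)$. For $N\ge1$, define $\psi_n(t)\in H^1$ by
$$\mathcal L_n\psi_n:=-\Delta\psi_n+Nb(\rho_n)\psi_n=\phi.\tag{7.1}$$
By (2.2), $\langle\mathcal L_nF,F\rangle\ge c\|F\|_{H^1}^2$, uniformly in $n$, $N$ and $t$.

For a weight $W$ we have Agmon's identity
$$\langle\mathcal L_nF,W^2F\rangle=\langle\mathcal L_n(WF),WF\rangle-\int|\nabla W|^2F^2.$$
Apply it to truncations of $W=e^{\sigma\langle x\rangle}$, with $\sigma>0$ small and fixed. This gives $\|W\mathcal L_n^{-1}h\|_{H^1}\le C\|Wh\|_{H^{-1}}$.

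We have $\psi_n\ge0$ and $-\Delta\psi_n\le\phi$. The mean value inequality and interior gradient estimates therefore give the first two bounds in
$$0\le\psi_n\le Ce^{-\sigma|x|},\qquad|\nabla\psi_n|\le C_Ne^{-\sigma|x|},\qquad\|e^{\sigma\langle x\rangle}\partial_t\psi_n\|_{L^2H^1}\le C_N.\tag{7.2}$$
For the third, note that $\mathcal L_n\partial_t\psi_n=-N\psi_n\partial_tb(\rho_n)$, and that
$$\partial_tb(\rho_n)=-\operatorname{div}(b(\rho_n)U_n)+b(\rho_n)^2\operatorname{div}U_n$$
is bounded in $L^2H^{-1}$.

By Arzelà–Ascoli, $\psi_n$ converges uniformly to the continuous function $\psi^N$ that solves (7.1) with $\rho$ in place of $\rho_n$. By the maximum principle, $\psi^N$ decreases as $N\to\infty$ to an upper semicontinuous function $\psi^\infty\ge0$.

Since $N\int b(\rho)(\psi^N)^2\le C$, for every $t$ we have $\psi^\infty(t)=0$ a.e. on $\{\rho(t)>0\}$. The mean value inequality passes to the limit and gives
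$$\psi^\infty(t,x)\le\frac{|B(x,\ell)\cap\{\rho(t)=0\}|}{|B(x,\ell)|}\sup_{B(x,\ell)}\psi^\infty(t,\cdot)+C\ell^2.$$
Letting $\ell\to0$ and using upper semicontinuity, we get $\{\psi^\infty>0\}\subset\mathcal V$. Proposition 4 and dominated convergence yield
$$e_N:=\int\psi^N\,d\overline Q+\int\rho_0(1+\theta_0)\psi^N(0)\,dx\longrightarrow0\qquad(N\to\infty).\tag{7.3}$$

### Step 2. The comparison function

Fix $k>K(2)$. Minimize $\iint|\nabla w|^2$ over $w\in K(1)+L^2H^1$ subject to
$$w=z\ \text{ on }\{\rho>0,\ z\le k\},\qquad w\ge k\ \text{ on }\{\rho>0,\ z>k\}.$$
This closed convex class contains $\min(z,k)$, and the functional is coercive on it by (2.2). By truncation, there is a minimizer $w_*$ with $0\le w_*\le k$.

Thus $w_*=\min(z,k)$ on $\{\rho>0\}$, and so
$$\sqrt\rho\,\nabla w_*\in L^2,\qquad\nabla w_*=0\ \text{ a.e. on }\{\rho>0,\ z>k\}.\tag{7.4}$$
Minimality gives
$$\iint\nabla w_*\cdot\nabla Y\ge0\tag{7.5}$$
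for every $Y\in L^2H^1$ that vanishes on $\{\rho>0,z\le k\}$ and is nonnegative on $\{\rho>0,z>k\}$.

Define
$$j(y)=\sqrt{1+y^2}-1,\qquad J(\theta,w)=\int_{K^{-1}(w)}^\theta j'(K(r)-w)\,dr.$$
Then $0\le J\le|\theta-K^{-1}(w)|$. The derivative
$$J_w=-\int_{K^{-1}(w)}^\theta j''(K(r)-w)\,dr$$
has the sign of $w-K(\theta)$. Since $K'\ge c$, it satisfies $|J_w|\le C|j'(K(\theta)-w)|$.

**Claim.** *There are $w_n\in H^1_{loc}([0,T]\times\mathbb R^d)$, with $0\le w_n\le k$ and $w_n(0)\le K(1)$, such that*
$$w_n\to w_*\ \text{ in }L^1_{loc},\qquad\sqrt{1+\rho_n}\,\nabla w_n\to\sqrt{1+\rho}\,\nabla w_*\ \text{ in }L^2,\tag{7.6}$$
$$\rho_nJ_w(\theta_n,w_n)D_tw_n\le C\rho_n|j'(z_n-w_n)||U_n||\nabla w_n|+\mathcal R_n,\tag{7.7}$$
*where $\iint e^{-\sigma|x|}|\mathcal R_n|\to0$.*

To prove this we use Landes' time regularization [13]:
$$\tau\partial_tw^\tau+w^\tau=w_*,\qquad w^\tau(0)=K(1).$$
Then $0\le w^\tau\le k$, and $w^\tau-w_*\to0$ in $L^2H^1$ as $\tau\to0$. Consider
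$$w=\min\{w^\tau,\ kg_M(\rho_n)\}.$$
On $\{\rho_n\le M\}$ we have $w=w^\tau$ and $\nabla w=\nabla w^\tau$ a.e. Almost everywhere,
$$|\nabla w|\le\mathbf 1_{\rho_n<M^2}|\nabla w^\tau|+k|\nabla g_M(\rho_n)|.$$
Dominated convergence and (3.2) give
$$
\begin{aligned}
&\limsup_n\big\|\sqrt{1+\rho_n}\nabla w-\sqrt{1+\rho}\nabla w_*\big\|_2\\
&\qquad\le C_M\|\nabla w^\tau-\nabla w_*\|_2+2\big\|\mathbf 1_{\rho\ge M}\sqrt{1+\rho}\nabla w_*\big\|_2+\frac{Ck}{\log M}.
\end{aligned}
$$

Distinguishing which function attains the minimum, we see that $w$ satisfies (7.7) with remainder
$$\rho_n\big(J_w(\theta_n,w^\tau)\partial_tw^\tau\big)_++\frac{Ck}{\log M}\rho_n|\operatorname{div}U_n|.$$
On $\{\rho>0\}$ we have $\tau\partial_tw^\tau=\min(z,k)-w^\tau$ and $w^\tau\le k$. Hence $J_w(\theta,w^\tau)\partial_tw^\tau\le0$ there. By (C), the first part of the remainder tends to $0$ in weighted $L^1$ for fixed $\tau$. The second part has weighted norm at most $Ck/\log M$.

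All the errors therefore vanish as $n\to\infty$, then $\tau\to0$, then $M\to\infty$. A diagonal choice of $\tau_n$ and $M_n$ proves the claim.

### Step 3. The comparison estimate

Put
$$y_n=z_n-w_n,\qquad J_n=J(\theta_n,w_n),\qquad Y_n=\psi_nj'(y_n),\qquad A_n=\frac{\kappa(\rho_n,\theta_n)}{\kappa_0(\theta_n)}.$$
By (H2), $c(1+\rho_n)\le A_n\le C(1+\rho_n)$ and $|A_n-1|\le C\rho_n$. Hence $A_n\to A=\kappa(\rho,\theta)/\kappa_0(\theta)$ a.e. and in $L^1_{loc}$, with $A=1$ on the vacuum.

Test the temperature equation with $Y_n$. We use (7.1) and the identities
$$j'(y_n)D_t\theta_n=D_tJ_n-J_wD_tw_n,$$
$$
\begin{aligned}
A_n\nabla z_n\cdot\nabla Y_n={}&A_n\nabla w_n\cdot\nabla Y_n+A_n\psi_nj''(y_n)|\nabla y_n|^2\\
&+\nabla j(y_n)\cdot\nabla\psi_n+(A_n-1)j'(y_n)\nabla y_n\cdot\nabla\psi_n.
\end{aligned}
$$
Dropping nonnegative terms and using $|j'|\le1$, we obtain
$$\iint\phi\,j(y_n)\le c_v\int\rho_{0n}(1+\theta_{0n})\psi_n(0)+\iint Q_n\psi_n+I_1+I_2+I_3,\tag{7.8}$$
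where
$$
\begin{aligned}
I_1={}&\iint\Big(N\rho_n\psi_n|y_n|+c_v\rho_nJ_n|D_t\psi_n|\\
&\qquad+|j'(y_n)|\big(p_n|\operatorname{div}u_n|\psi_n+C\rho_n|\nabla z_n||\nabla\psi_n|\big)\Big),\\
I_2={}&\iint\Big(c_v\rho_n\psi_nJ_wD_tw_n+C\rho_n|j'(y_n)||\nabla w_n||\nabla\psi_n|\Big),\\
I_3={}&-\iint A_n\nabla w_n\cdot\nabla Y_n.
\end{aligned}
$$
To bound the upper limit of (7.8), we may assume $w_n\to w_*$ a.e. Then $y_n\to(z-k)_+$ a.e. on $\{\rho>0\}$.

*The term $I_1$.* Let
$$\delta_k=\iint_{z>k}e^{-\sigma|x|}\rho\theta^{a+9/8},$$
so that $\delta_k\to0$ as $k\to\infty$. By (C) and (3.4),
$$\limsup_n\iint e^{-\sigma|x|}\rho_n\big(|y_n|+J_n^2+\theta_n^{a+9/8}j'(y_n)^2\big)\le C\delta_k.\tag{7.9}$$
For the time derivative of $\psi_n$, use
$$\int\rho_nJ_n|\partial_t\psi_n|\le\|e^{-\sigma|x|/2}\sqrt{\rho_n}\|_3\,\|e^{-\sigma|x|/2}\sqrt{\rho_n}J_n\|_2\,\|e^{\sigma|x|}\partial_t\psi_n\|_6.$$
For the other products, use Cauchy–Schwarz, $|\nabla z_n|\le C\theta_n^a|\nabla\theta_n|$, and the $L^2$ bounds on $\sqrt{\rho_n}U_n$, $\sqrt{\rho_n}\operatorname{div}u_n$ and $\sqrt{\rho_n}\theta_n^{(a-9/8)/2}\nabla\theta_n$. With (7.2) and (7.9) this gives
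$$\limsup_nI_1\le C_N(\delta_k+\sqrt{\delta_k}),$$
where $C_N$ does not depend on $k$.

*The term $I_2$.* By (7.4), $j'(y_n)\to0$ a.e. where $\sqrt\rho\,\nabla w_*\ne0$. So (7.6) gives $\sqrt{\rho_n}\,j'(y_n)\nabla w_n\to0$ in $L^2$. By (7.7), $\limsup_nI_2\le0$.

*The term $I_3$.* We have $j''(y_n)\le C_k(1+z_n)^{-3}$, so $j''(y_n)|\nabla z_n|\le C_k|\nabla\theta_n|$. Hence $\sqrt{A_n}\nabla Y_n$ is bounded in $L^2$. Along a subsequence, $Y_n\rightharpoonup Y$ in $L^2H^1$ and $\sqrt{A_n}\nabla Y_n\rightharpoonup\sqrt A\nabla Y$ in $L^2$. By (7.6), $\sqrt{A_n}\nabla w_n\to\sqrt A\nabla w_*$ strongly in $L^2$.

On $\{\rho>0\}$ we have $Y=\psi^Nj'((z-k)_+)$. So $Y$ is admissible in (7.5), and by (7.4), $\nabla w_*\cdot\nabla Y=0$ a.e. on $\{\rho>0\}$. Since $A=1$ elsewhere,
$$\lim_nI_3=-\iint\nabla w_*\cdot\nabla Y\le0.$$

Because $j$ is Lipschitz, we have proved
$$\limsup_n\iint\phi\,j(z_n-w_*)\le Ce_N+C_N(\delta_k+\sqrt{\delta_k}).$$
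By (7.3), the right side is arbitrarily small if we choose first $N$ and then $k$ large. The function $w_*$ does not depend on $n$, and $|y|\le j(y)+\sqrt{2j(y)}$. It follows that $(z_n)$ is Cauchy in $L^1(\phi\,dx\,dt)$.

Since $K^{-1}$ is Lipschitz, $\theta_n$ converges strongly in $L^1_{loc}$. Its limit must be $\theta$, which proves Proposition 5. ∎

## 8. Proof of the Theorem

We may now assume that $\theta_n\to\theta$ a.e.

**Energy.** Add the temperature equation to (2.5) with $\varphi=G_M$. Omitting the index $n$,
$$
\begin{aligned}
&\partial_t\big(\rho(G_M(u)+c_v\theta)\big)+\operatorname{div}\big(\rho(G_M(u)+c_v\theta)U-(\mathbb S-pI)\Pi_M(u)\big)\\
&\qquad-\Delta K(\theta)-\operatorname{div}(\kappa_1\nabla\theta)=r_M.
\end{aligned}\tag{8.1}
$$
Fix $M$ and let $n\to\infty$. The first line converges by §4, and $\Delta K(\theta_n)$ converges by Proposition 5. For the remaining term write
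$$\kappa_1\nabla\theta_n=\frac{\kappa_1(\rho_n,\theta_n)}{\sqrt{\rho_n}\,\theta_n^{(a-9/8)/2}}\cdot\sqrt{\rho_n}\,\theta_n^{(a-9/8)/2}\nabla\theta_n.$$
The first factor is at most $C\sqrt{\rho_n}\theta_n^{(a+9/8)/2}$ in modulus, so it converges in $L^2_{loc}$ by (4.1). The second is bounded in $L^2$ by (3.4). Its weak limit is identified by (4.1) and $\nabla\theta_n\rightharpoonup\nabla\theta$.

Thus the limit satisfies (8.1), with $U=u$ and with the corresponding initial data. By (3.5), the right side is a measure of mass at most $\omega(M)$.

Now let $M\to\infty$. By Proposition 3, $\rho|u|^3$ and $(|\mathbb S|+p)|u|$ are locally integrable. Dominated convergence gives the total energy equation in (1.1), with initial value $\frac12\rho_0|u_0|^2+c_v\rho_0\theta_0$.

**Entropy.** The approximate solutions satisfy
$$\partial_t(\rho s)+\operatorname{div}\Big(\rho sU-\frac{\kappa\nabla\theta}\theta\Big)=\frac Q\theta+\frac{\kappa|\nabla\theta|^2}{\theta^2}-\rho\operatorname{div}(u^\sharp+\varepsilon v).$$
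The last term tends to $0$ in $L^1_{loc}$ by (3.1) and (3.3). We have $\sqrt{\rho_n}s_n\to\sqrt\rho\,s$ in $L^2_{loc}$ by (C), and the initial entropies converge in $L^1_{loc}$.

By (4.1) and Proposition 5, $\sqrt{\kappa(\rho_n,\theta_n)}\to\sqrt{\kappa(\rho,\theta)}$ in $L^2_{loc}$. Together with (2.7), this gives
$$\sqrt{\kappa(\rho_n,\theta_n)}\,\frac{\nabla\theta_n}{\theta_n}\rightharpoonup\sqrt{\kappa(\rho,\theta)}\,\frac{\nabla\theta}\theta\quad\text{in }L^2.$$
So the left side converges in distributions.

Finally, $Q_n/\theta_n$ is a nonnegative quadratic form in the weakly convergent variable $\sqrt{\mu_n}\mathbb Du_n$. Its coefficients are bounded and converge a.e. on $\{\rho>0\}$. Weak lower semicontinuity gives the entropy inequality and the last bound in item 1. The other assertions were proved in §§4–5. ∎

## References

1. D. G. Aronson, Non-negative solutions of linear parabolic equations, *Ann. Scuola Norm. Sup. Pisa* 22 (1968).
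2. D. Bresch, B. Desjardins, On the existence of global weak solutions to the Navier–Stokes equations for viscous compressible and heat conducting fluids, *J. Math. Pures Appl.* 87 (2007).
3. D. Bresch, B. Desjardins, E. Zatorska, Two-velocity hydrodynamics in fluid mechanics, Part II, *J. Math. Pures Appl.* 104 (2015).
4. D. Bresch, A. Vasseur, C. Yu, Global existence of entropy-weak solutions to the compressible Navier–Stokes equations with non-linear density dependent viscosities, *J. Eur. Math. Soc.* 24 (2022); arXiv:1905.02701.
5. H. Dong, D. Kim, On the $L_p$-solvability of higher order parabolic and elliptic systems with BMO coefficients, *Arch. Ration. Mech. Anal.* 199 (2011).
6. E. Feireisl, *Dynamics of Viscous Compressible Fluids*, Oxford University Press, 2004.
7. E. Feireisl, A. Novotný, *Singular Limits in Thermodynamics of Viscous Fluids*, Birkhäuser, 2009.
8. E. Feireisl, A. Vasseur, New perspectives in fluid dynamics: mathematical analysis of a model proposed by Howard Brenner, in *New Directions in Mathematical Fluid Mechanics*, Birkhäuser, 2010.
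9. B. Guo, B. Xie, On the dynamics of Navier–Stokes–Fourier equations, arXiv:1712.02510.
10. X. Huang, J. Li, Global classical and weak solutions to the three-dimensional full compressible Navier–Stokes system with vacuum and large oscillations, *Arch. Ration. Mech. Anal.* 227 (2018).
11. I. Lacroix-Violet, A. Vasseur, Global weak solutions to the compressible quantum Navier–Stokes equation and its semi-classical limit, *J. Math. Pures Appl.* 114 (2018).
12. O. Ladyzhenskaya, V. Solonnikov, N. Ural'tseva, *Linear and Quasi-linear Equations of Parabolic Type*, AMS, 1968.
13. R. Landes, On the existence of weak solutions for quasilinear parabolic initial-boundary value problems, *Proc. Roy. Soc. Edinburgh A* 89 (1981).
14. Q. Lei, X. Song, Global existence and large-time behavior of strong solutions to the two-dimensional full compressible Navier–Stokes equations with degenerate heat conductivity and large initial data, arXiv:2611.33110; see also arXiv:2611.37646.
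15. J. Li, Z. Xin, Global existence of weak solutions to the barotropic compressible Navier–Stokes flows with degenerate viscosities, arXiv:1504.06826.
16. P.-L. Lions, B. Perthame, Lemmes de moments, de moyenne et de dispersion, *C. R. Acad. Sci. Paris Sér. I* 314 (1992).
17. A. Mellet, A. Vasseur, On the barotropic compressible Navier–Stokes equations, *Comm. Partial Differential Equations* 32 (2007).
18. P. B. Mucha, M. Pokorný, E. Zatorska, Heat-conducting, compressible mixtures with multicomponent diffusion: construction of a weak solution, *SIAM J. Math. Anal.* 47 (2015).
19. M. E. Taylor, *Partial Differential Equations III*, Springer, 1996.
20. A. Vasseur, C. Yu, Existence of global weak solutions for 3D degenerate compressible Navier–Stokes equations, *Invent. Math.* 206 (2016).
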